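# The directed spanning forest and the Brownian tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join each point of a Poisson process on $\mathbb R^d$ to the nearest point with a larger $d$th co-ordinate. In the plane this directed spanning forest is known to converge to the Brownian web. We find its scaling limit in every higher dimension. For $d\ge3$ a large river basin converges, as a measured tree embedded in space, to the Brownian continuum random tree carrying a Brownian snake. We deduce exact asymptotics for the depth and volume of a basin, and Hack's law with exponent $1/2$. At the critical dimension $d=3$ there are logarithmic corrections, whose constants we compute. The same results hold for the discrete directed spanning forest and for Howard's model.

## 1 Introduction

Let $\omega$ be a Poisson process of intensity $1$ on $\mathbb R^d$, and put $D=d-1$. Write $z=(\bar z,t(z))\in\mathbb R^D\times\mathbb R$ and call $t(z)$ the *height* of $z$. Let $h(z)$ be the point of $\omega$ closest to $z$ among those of greater height. The *directed spanning forest* (DSF) has vertex set $\omega$ and edges $\langle u,h(u)\rangle$. We regard it as a river network in which water flows from $u$ to $h(u)$.

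The model is due to Baccelli and Bordenave [BB]. Coupier and Tran [CT] showed that it is connected for $d=2$. Roy, Saha and Sarkar [RSS] studied a lattice version. They proved that it is connected exactly when $d\le3$, and that it converges to the Brownian web when $d=2$. For the Poisson model, the planar limit was obtained by Coupier, Saha, Sarkar and Tran [CSST], and the dichotomy by Garcia-Sanchez [GS]. We shall use one case of the latter.

**Theorem A** ([GS], Theorem 1.1). *For $d=3$ the DSF is almost surely a single tree.*

These works leave open the scaling limit for $d\ge3$. Brownian motions in $\mathbb R^D$ then do not meet, so the limit cannot be a web. We show that the right object to rescale is a basin.

The *basin* of a vertex $v$ consists of the vertices $u$ with $h^g(u)=v$ for some $g\ge0$, and $g$ is the *generation* of $u$. Add a point at the origin and let $\mathcal T$ be its basin. Let $H$ be its largest generation, or *depth*, and let $V$ be its number of vertices. Hack's law is the empirical power law relating $H$ to $V$. For Howard's model in the plane its exponent is $2/3$ [RSS2]; see also [Sa]. Those arguments use planar duality.

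In higher dimensions, precise results are available for independent coalescing walks, whose basins are voter model clusters. Sawyer [Saw] and Bramson and Griffeath [BG] found the size and survival probability of a cluster. Bramson, Cox and Le Gall [BCL] proved convergence of its mass distribution to super-Brownian motion. They rely on the Markov structure of the voter model, which the DSF lacks. To our knowledge, even the order of $\mathbb P(H\ge n)$ was unknown for the DSF with $d\ge3$.

We now describe the limit. Let $\mathbb K$ be the space of compact metric spaces $(X,\mathsf d)$ with a root $o$, a finite measure $\nu$ and a continuous map $\varphi:X\to\mathbb R^d$, up to isomorphism. We use the spatial Gromov–Hausdorff–Prokhorov topology [ADH, BCK]. Convergence means that, after isometric embedding in one compact space, the sets converge in Hausdorff distance, the roots converge, the measures converge weakly, and $\varphi_n(x_n)\to\varphi(x)$ whenever $x_n\to x$. On $\mathbb K$ we write $H=\max\mathsf d(o,\cdot)$ and $V=\nu(X)$.

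Sample an excursion $e$ from Itô's measure, normalized so that $\{\max e>r\}$ has mass $1/r$. The function $2e$ codes a rooted real tree, Aldous' Brownian tree [Al], and $\nu$ is the image of Lebesgue measure. Let $Z$ be standard $\mathbb R^D$-valued Brownian motion indexed by the tree, with $Z_o=0$, and set $\varphi(u)=(Z_u,-\mathsf d(o,u))$. This defines a $\sigma$-finite measure $\mathbb N$ on $\mathbb K$. We use the following facts [LG1, LG2], where $\mathbf e$ is the normalized Brownian excursion.

* **(N1)** $\mathbb N(H>r)=2/r$ and $\mathbb N(V>m)=\sqrt{2/(\pi m)}$. Given $V$, the ratio $H/\sqrt V$ has the law of $2\max\mathbf e$.
* **(N2)** Under $\mathbb N(dX)\,\nu(du_1)\cdots\nu(du_k)$, the tree spanned by $o,u_1,\dots,u_k$ is distributed as counting measure on the $(2k-3)!!$ binary shapes with $k$ labelled leaves, times Lebesgue measure on the $2k-1$ edge lengths.
* **(N3)** For $k=1$, the subtrees attached to the segment from $u_1$ to $o$ form a Poisson process of intensity $ds\otimes\mathbb N$.

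Let $\mu$ be the asymptotic height gained per step along a DSF path, and $\sigma^2$ the asymptotic variance per step of a horizontal co-ordinate. Put
$$a_n=n\quad(d\ge4),\qquad a_n=\frac n{\log(e+n)}\quad(d=3).$$
Given $\beta>0$, set $b_n=\beta a_n$. Let $\mathcal T^{(n)}$ be the basin $\mathcal T$ rooted at the origin, with edges of length $1/n$, mass $1/(nb_n)$ at each vertex, and
$$\varphi(u)=\Big(\frac{\bar u}{\sigma\sqrt n},\frac{t(u)}{\mu n}\Big).$$

**Theorem 1.1.** *Let $d\ge3$. There exists $\beta\in(0,\infty)$ such that, for every $\delta>0$,*
$$b_n\,\mathbb P\big(\mathcal T^{(n)}\in\cdot\,,\ H\ge\delta n\big)\longrightarrow\mathbb N(\,\cdot\,,\ H\ge\delta)$$
*weakly on $\mathbb K$. For $d=3$ we have $\beta=4\pi\mu\sigma^2$.*

**Theorem 1.2.** *For $d\ge4$,*
$$\mathbb P(H\ge n)\sim\frac2{\beta n},\qquad\mathbb P(V\ge m)\sim\sqrt{\frac2{\pi\beta m}},$$
*and given $V\ge m$, the ratio $H/\sqrt V$ converges in law to $2\beta^{-1/2}\max\mathbf e$ as $m\to\infty$. For $d=3$,*
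$$\mathbb P(H\ge n)\sim\frac{2\log n}{\beta n},\qquad\mathbb P(V\ge m)\sim\sqrt{\frac{\log m}{\pi\beta m}},$$
*and given $V\ge m$, the ratio $H/\sqrt{V\log V}$ converges in law to $\sqrt{2/\beta}\,\max\mathbf e$.*

The next result needs no conditioning. Graft a Poisson process of trees of intensity $ds\otimes\mathbb N$ on a half-line, rooted at its endpoint. Embed the half-line as the graph of a Brownian motion going upwards, and translate each grafted tree to its point of attachment. This is the self-similar Brownian tree $\mathcal T^\infty$.

**Theorem 1.3.** *Let $d\ge3$ and $r>0$. The ball of graph radius $rn$ about the origin in the DSF, rescaled as above, converges in law in $\mathbb K$ to the ball of radius $r$ about the root of $\mathcal T^\infty$.*

Thus the connected tree in dimension $3$ has the same type of limit as each of the infinitely many trees in higher dimensions.

**Theorem 1.4.** *Theorems 1.1–1.3 hold for the discrete DSF of [RSS] and for Howard's model [GRS] on $\mathbb Z^d$, $d\ge3$, for every density $p\in(0,1)$ of open sites, with the origin conditioned to be open. For $d=3$ the constant is $\beta=4\pi p\mu\sigma^2$.*

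The proof has three parts. We first cut the environment of a path into i.i.d. slabs, and use them to prove a law of large numbers for the tributaries of the path. We then add paths one at a time, which identifies all moments of a basin. Finally, a mass transport argument over a sequence of scales shows that deep basins are rarely thin.

Several ingredients have precedents. The regeneration event is modelled on [CSST], and the comparison with independent paths on [RSS]. The count of tributaries is a version of the classical theorems on the range of a random walk [DE, Sp]. Adding paths one at a time follows the use of Wilson's algorithm in [PR]. Passing from finite samples to the whole tree through a lower mass bound follows [ALW], as in [ANS], where that bound is also obtained by iterating over scales. A limit theorem of the same type for high-dimensional percolation is proved in [BH].

Section 2 constructs the slabs. Sections 3 and 4 treat two paths and $k$ paths. Section 5 contains the estimates on thin basins. We prove Theorems 1.1–1.3 in Section 6 and Theorem 1.4 in Section 7. A lemma on planar random walks is proved in the Appendix.

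## 2 Construction of the process

Throughout, $C$ and $c$ are positive constants which may change from line to line. The *path* from $z\in\mathbb R^d$ is the sequence $z_i=h^i(z)$, $i\ge0$. Define the *half-ball* and the *explored region* by
$$B(z)=\{w:t(w)>t(z),\ |w-z|\le|h(z)-z|\},\qquad\mathcal E(z)=\{z\}\cup\bigcup_{i\ge0}B(z_i).$$
We use the Mecke formula [LP] and two standard facts.

**(F1)** Given finitely many paths, the configuration outside their explored regions is Poisson. Inside, its only points are vertices of the paths. This is the strong Markov property, and it also applies to explorations halted at a stopping time.

**(F2)** For a translation invariant property of a vertex and any $g\ge0$, the expected number of vertices in generation $g$ of $\mathcal T$ with the property equals the probability that the origin has it. This is mass transport from $u$ to $h^g(u)$.

Let $V_g$ be the number of vertices of $\mathcal T$ in generations at most $g$. By (F2), $\mathbb EV_g=g+1$.

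**Lemma 2.1.** *Put $r_i=|z_{i+1}-z_i|$. There is $\eta>0$ such that, with probability at least $1-Ce^{-cm}$,*
$$\sum_{i<m}r_i\mathbf 1(r_i>\kappa)\le C\kappa^{1-d}m\ \text{ for all }\kappa\ge1,\qquad t(z_m)-t(z)\ge\eta m.$$

**Proof.** Let $A_m$ be the volume of $\bigcup_{i<m}B(z_i)$. By the Mecke formula, $(z_1,\dots,z_m)$ has density $e^{-A_m}$ on the set of possible sequences. At intensity $1/2$ the density on the same set is $2^{-m}e^{-A_m/2}$. Hence $\mathbb Ee^{A_m/2}=2^m$ and $\mathbb P(A_m>2m)\le(2/e)^m$.

For $i<j$ we have $|z_j-z_i|\ge r_i$. So the steps with $r_i\in(2^k,2^{k+1}]$ give disjoint half-balls of radius $2^{k-1}$ inside the union, and there are at most $C2^{-kd}A_m$ of them. Summing over $k$ proves the first bound. In particular $\sum_{i<m}r_i\le Cm$.

The sequences with total length at most $Cm$ and total rise at most $\eta m$ have volume at most $C_0^m(\eta m)^m/m!\le(eC_0\eta)^m$. The density is at most $1$, so the second bound holds for small $\eta$. ∎

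Fix a large $\kappa\ge1$, put $L=3\kappa$, and call the heights in $L\mathbb Z$ *levels*. For a level $\ell>t(z)$, let $v$ be the first point of the path whose half-ball reaches above $\ell$, and put $y=(\bar v,\ell)$. Call $\ell$ *good* if $t(v)\ge\ell-\kappa$. A good level is a *regeneration level*, with *base* $y$, if the following hold.

* **(R1)** No point of $\omega$ with height in $(t(v),\ell]$ is within distance $2\kappa$ of $v$.
* **(R2)** Exactly one point of $\omega$ above $\ell$ is within distance $2\kappa$ of $y$, and it is within distance $\kappa$ of $y$.

In this case $h(v)=h(y)$ and $|h(v)-v|\le2\kappa$. Above $\ell$, the path therefore has the same vertices as the path from $y$. Let $Q$ be the Poisson law on $\{t>0\}$ conditioned on (R2) for $y=0$.

A *slab* is the whole configuration between consecutive regeneration levels, seen from the lower base, together with its thickness. The initial slab runs from $z$ to the first regeneration level. The *size* of a slab is the sum of its thickness and of the length and number of steps of the path in it.

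**Proposition 2.2.** *The slabs are independent. After the initial one they are identically distributed, with a law not depending on $z$, and have thickness $L$ with positive probability. Their sizes have exponential tails, uniformly in $z$. The configuration above each base has law $Q$.*

**Proof.** The point $y$, the goodness of $\ell$ and (R1) are determined below $\ell$, while (R2) involves only heights in $(\ell,\ell+2\kappa]$. So the event that $\ell$ is the first regeneration level is the intersection of (R2) with an event determined below $\ell$. Hence the configuration above the first base has law $Q$ and is independent of the initial slab. Iteration gives the i.i.d. structure. As $Q$ has a bounded density with respect to the Poisson law, it suffices to bound the size of the initial slab.

Assume the conclusions of Lemma 2.1. There are at least $\eta m/L-1$ levels in $(t(z),t(z)+\eta m)$. Each one that is not good lies in $(t(z_i)+\kappa,t(z_i)+r_i)$ for some $i<m$, and this interval contains at most $r_i/\kappa$ levels. So at most $C\kappa^{-d}m$ of them are not good. We fix $\kappa$ so large that this is less than $\eta m/(2L)$.

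Let $\mathcal F_\ell$ be generated by $\omega$ below $\ell-\kappa$ and by the exploration of the path until a growing half-ball first touches $\ell$. It determines whether $\ell$ is good and which lower levels are regeneration levels. If $\ell$ is good, no revealed point is higher than $v$, and nothing above $\ell$ has been revealed. Then (R1) and (R2) hold with conditional probability at least $c$. So the first $j$ good levels all fail with probability at most $(1-c)^j$. It follows that the initial slab has size at most $Cm$ with probability at least $1-Ce^{-cm}$.

Finally, under $Q$, require the point in (R2) to be near $(0,0.9\kappa)$ and another point to be near $(0,2.5\kappa)$. Require that there be no other point below $L$ within distance $10\kappa$, and that (R2) hold at level $L$. This has positive probability and makes $L$ a regeneration level. ∎

The horizontal displacement across a slab is non-degenerate, and by symmetry it is centred with scalar covariance. The usual results for i.i.d. sums now give $\mu,\sigma>0$ such that, for every $q<\infty$,
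$$\Big\|\max_{j\le g}\big(|t(z_j)-t(z)-\mu j|+|\bar z_j-\bar z|\big)\Big\|_q\le C_q\sqrt g.\tag{2.1}$$
They also show that a path, viewed as a function of height, converges under diffusive scaling to Brownian motion with variance $\sigma^2/\mu$.

## 3 Independent processes and coupling

Let $\omega,\omega'$ be independent Poisson processes. Let $z,z'$ have heights $nr,nr'$ with $r,r'\in[0,1]$, and add $z$ to $\omega$. Let $\gamma$ be the path from $z$ in $\omega$ and $\gamma'$ the path from $z'$ in $\omega'$, with explored regions $\mathcal E$ and $\mathcal E'$.

For a horizontal vector $x\in\mathbb R^D$, call $\gamma'+x$ the *free path*. The *spliced path* is the path from $z'+x$ in
$$(\omega\cap\mathcal E)\cup\big((\omega'+x)\setminus\mathcal E\big).\tag{3.1}$$
By (F1), $\gamma$ and the spliced path have the joint law of two DSF paths. The spliced path follows the free path as long as the half-balls of the latter avoid $\mathcal E$.

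Let $\ell_1<\ell_2<\cdots$ be the common regeneration levels of $\gamma$ and $\gamma'$, with bases $y_i,y_i'$. The *joint slab* $\xi_i$ is the pair of recentred configurations between $\ell_i$ and $\ell_{i+1}$. We are intersecting two independent aperiodic renewal processes with exponential tails (see [Li], and Section 3.2 of [RSS]). Hence the $\xi_i$ are i.i.d., their law does not depend on $z,z'$, and their sizes have exponential tails. So does the total size of the slabs meeting the heights from $n(r\vee r')$ to $\ell_1$, uniformly in $z,z'$. Put $\lambda=\mathbb E(\ell_2-\ell_1)$.

Set $S_i=\bar y_i-\bar y_i'$. This is a symmetric random walk. Its steps have a density, being differences of co-ordinates of Poisson points. Comparing central limit theorems shows that their covariance is $\varsigma^2I$ with $\varsigma^2=2\lambda\sigma^2/\mu$.

Let $\rho_i$ be $4\kappa$ plus the total length of the two paths in $\xi_i$, and let $K_i\subset\mathbb R^D$ be the closed ball with centre $S_i$ and radius $\rho_i$. Then $|S_{i+1}-S_i|\le\rho_i$, and $\mathcal E$ can meet $\mathcal E'+x$ between $\ell_i$ and $\ell_{i+1}$ only if $x\in K_i$. Let $K_0$ be the set of $x$ for which they meet at a height at most $\ell_1$. Its volume has bounded moments. Define
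$$i(x)=\min\{i\ge0:x\in K_i\},\qquad e(x)=\ell_{i(x)},$$
with $\ell_0=0$, and $e(x)=\infty$ if there is no such $i$. Only one half-ball of a path crosses a given regeneration level, and its centre is at most $\kappa$ below that level. Therefore:
$$\text{if the half-ball of a point $v$ of $\gamma$ or $\gamma'+x$ meets the other explored region, then }e(x)\le t(v)+\kappa.\tag{3.2}$$

Suppose $i(x)=i\ge3$. The spliced path then passes through the first vertex of the free path above $\ell_{i-1}$. If it merges with $\gamma$, let $R(x)$ be the least radius of a ball about $y_i$ containing all the half-balls it uses from that vertex until merging. In all other cases put $R(x)=\infty$.

From that vertex onwards, the spliced path only sees (3.1) above $\ell_{i-1}$. Consequently,
$$\text{on }\{i(x)=i\},\ R(x)\text{ is a fixed function of }x-S_{i-2}\text{ and }\xi_{i-2},\xi_{i-1},\dots.\tag{3.3}$$

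**Proposition 3.1.** *There are constants $0<\alpha\le\alpha'<\infty$ such that, for $s\in[0,2]$ and $\Delta=(s-r\vee r')^+$,*

*(a) $a_n^{-1}\operatorname{Leb}\{x:e(x)\le ns\}\to\alpha'\Delta$;*

*(b) $a_n^{-1}\operatorname{Leb}\{x:e(x)\le ns,\ R(x)<\infty\}\to\alpha\Delta$;*

*(c) $a_n^{-1}\operatorname{Leb}\{x:e(x)\le2n,\ n^{1/4}<R(x)<\infty\}\to0$.*

*The convergence holds in every $L^q$, uniformly in $z,z'$. For $d=3$, $\alpha=\alpha'=4\pi\sigma^2/\mu$.*

**Proof.** There are $n\Delta/\lambda+o(n)$ joint slabs below $ns$ in probability, and never more than $2n$. The sets $K_0,K_1,K_2$ contribute $O(1)$. So it suffices to study the first $N$ joint slabs as $N\to\infty$, and uniformity is automatic.

Extend $(\xi_i)$ to a two-sided i.i.d. sequence, and from now on define $K_i$ from $\xi_i$ for all $i\in\mathbb Z$. For $x\in K_i\setminus(K_{i-1}\cup K_{i-2})$, let $R_i(x)$ be the function in (3.3).

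*The case $d\ge4$.* For $M\in(0,\infty]$ and $2\le m\le\infty$, put
$$Y_i(m)=\operatorname{Leb}\Big\{x\in K_i\setminus\bigcup_{j=1}^mK_{i-j}:R_i(x)<M\Big\}.$$
This is stationary and ergodic in $i$, decreasing in $m$, and at most $\operatorname{Leb}K_i$. Up to an error $O(1)$, the measure of $\{x:i(x)\le N,\ R(x)<M\}$ is $\sum_{i=3}^NY_i(i-1)$. Bound the terms below by $Y_i(\infty)$, and above by $Y_i(m)$ for $i>m$. The ergodic theorem then shows that the sum divided by $N$ tends to $\theta_M=\mathbb EY_0(\infty)$. By monotone convergence, $\theta_M\uparrow\theta_\infty$.

This proves (b) and (c), with $\alpha=\theta_\infty/\lambda$. Dropping the condition on $R$ gives (a). Domination by $\sum\operatorname{Leb}K_i$ gives convergence in $L^q$.

It remains to show $\theta_\infty>0$. Take $y_0=y_0'=0$. The standard bound on the concentration function of a random walk gives $\mathbb P(x\in K_{-j})\le Cj^{-D/2}$, and each term tends to $0$ as $|x|\to\infty$. Since $D\ge3$, for all large $|x|$ we have $x\notin\bigcup_{j<0}K_j$ with probability at least $1/2$.

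This event is independent of the configurations above height $0$. Let $w\in\omega$ and $w'\in\omega'+x$ be the two points supplied by (R2). With positive probability $t(w')<t(w)$, and neither configuration has another point of positive height within distance $3|x|$ of the origin. Then the step from $w$ is longer than $|x|$, so $x\in K_0$. Also $w'\notin\mathcal E$, and the spliced path goes to $w'$ and then to $w$. Integrating over $x$ gives $\theta_\infty>0$.

*The case $d=3$.* Part (a), with $\alpha'=2\pi\varsigma^2/\lambda=4\pi\sigma^2/\mu$, follows from Lemma 8.1(i). Condition on $\xi_{i-2},\xi_{i-1},\dots$, and apply Lemma 8.1(ii) to the earlier slabs. By (3.3), for $i\ge5$,
$$\mathbb E\operatorname{Leb}\{x:i(x)=i,\ R(x)\ge M\}\le\varepsilon_M/\log i,$$
where
$$\varepsilon_M=C\,\mathbb E\int_{K_0\setminus(K_{-1}\cup K_{-2})}\log(2+|x-S_{-2}|)\,\mathbf 1(R_0(x)\ge M)\,dx.$$
Above $\ell_{-2}$ the two configurations have law $Q\otimes Q$. So, for each fixed $x-S_{-2}$, their splice along the path from $y_{-2}$ is absolutely continuous with respect to a Poisson process. By Theorem A, $R_0(x)<\infty$ almost surely. Dominated convergence gives $\varepsilon_M\to0$. Summing over $i\le N$ proves (b) and (c) in $L^1$, with $\alpha=\alpha'$. Domination by (a) gives $L^q$. ∎

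## 4 Joint paths

Consider the vertices with heights in the *window* $[0,n]$. Call two of them equivalent if their paths share a vertex in the window, and let $\mathcal C(u)$ be the class of $u$. Define a measure $\mathbb Q_k$, depending on $n$, by
$$\mathbb Q_k[F]=\frac1{n(\alpha na_n)^{k-1}}\,\mathbb E\sum_{u_1\in\omega\cap([0,1]^D\times[0,n])}\ \sum_{u_2,\dots,u_k\in\mathcal C(u_1)}F(\omega,u_1,\dots,u_k).$$
We only use functions $F$ invariant under horizontal translations. By horizontal mass transport, the points $u_i$ are then exchangeable. Under the probability measure $\mathbb Q_1$, the point $u_1$ is added to a Poisson process at a uniform height.

Given $u_1,\dots,u_k$, put $\mathcal E_j=\mathcal E(u_j)$ and $\mathcal E=\bigcup_j\mathcal E_j$. Take an independent $\omega'$, with law $\mathbb P'$, and let $\gamma^*$ be the path from $(x,nr)$ in the configuration (3.1) built from this $\mathcal E$. Say that $\gamma^*$ *joins* if it shares a vertex in the window with one of the $k$ paths. Let
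$$\mathbb L=\mathbb Q_k\otimes\mathbb P'\otimes dr\otimes\frac{dx}{\alpha a_n},\qquad r\in[0,1].$$
For $F$ depending only on the paths, (F1) and the Mecke formula give
$$\mathbb Q_{k+1}[F;\ u_{k+1}\notin\mathcal E]=\mathbb L\big[F;\ (x,nr)\notin\mathcal E,\ \gamma^*\text{ joins}\big],\tag{4.1}$$
where $\gamma^*$ is the last path on the right.

Section 3 applies to the path from $u_j$ and the free path from $(x,nr)$. Write $e_j$, $R_j$ for the resulting quantities, and $\gamma^j$ for the path spliced with $\mathcal E_j$ alone.

Let $ns_{ij}$ be the height of the first common vertex of paths $i$ and $j$. Put $s_1=1$ and $s_j=\min_{i<j}s_{ij}$. The part of path $j$ below $ns_j$ is *branch $j$*. If $\gamma^*$ joins, some half-ball of the free path with centre in the window meets $\mathcal E$. By (3.2), one of the events
$$X_j=\{e_j(x)\le ns_j+\kappa\},\qquad j\le k,\tag{4.2}$$
must then occur.

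**Lemma 4.1.** *We have $\mathbb Q_k[1]\le C_k$. If $F\ge0$ involves only $j$ of the points $u_i$, and possibly $\omega$ and independent randomness, then $\mathbb Q_k[F]\le C_k\mathbb Q_j[F^2]^{1/2}$.*

**Proof.** Put $m_k=\mathbb Q_1[|\mathcal C(u_1)|^k]$. If the class contains a point at a large distance $\rho$, one of two paths travels a distance $\rho/2$ inside the window. By Lemma 2.1 and the Mecke formula this has exponentially small probability. So $m_k<\infty$.

Let $G(u_j)$ be the number of vertices of path $j$ in the window plus
$$n\int_0^1\mathbb E'\operatorname{Leb}\{x:e_j(x)\le2n\}\,dr.$$
Under $\mathbb Q_1$ we have $\|G\|_k\le C_kna_n$, by Proposition 3.1. From (4.1), (4.2), exchangeability and Hölder's inequality,
$$m_k\le k\,\mathbb Q_1\big[G(u_1)|\mathcal C(u_1)|^{k-1}\big]\le k\|G\|_k\,m_k^{1-1/k}.$$
Hence $m_k\le C_k(na_n)^k$, which is the first claim. For the second, write
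$$\mathbb Q_k[F]=\mathbb Q_j\big[F\cdot(|\mathcal C(u_1)|/\alpha na_n)^{k-j}\big]$$
and use the Cauchy–Schwarz inequality. ∎

Thus a property which is unlikely for one path, or for one pair of paths, remains unlikely under $\mathbb Q_k$. In particular $\mathbb Q_{k+1}(u_{k+1}\in\mathcal E)=O(1/a_n)$.

Rescale heights by $n$ and horizontal distances by $\sigma\sqrt{n/\mu}$. We record a $k$-tuple by its starting heights $r_i$, its merging heights $s_{ij}$, and its linearly interpolated paths $\pi_i$. The paths are extended as constants below $r_i$ and carry the uniform topology on $[0,1]$.

Define limit measures $\Lambda_k$ recursively. Under $\Lambda_1$, the height $r_1$ is uniform and $\pi_1$ is a Brownian motion started at $0$ at time $r_1$. To obtain $\Lambda_{k+1}$, choose $j\le k$, $s\in[r_j,s_j]$ and $r\in[0,s]$ according to counting and Lebesgue measures. Take an independent Brownian motion $W$. The new path is $W-W(s)+\pi_j(s)$ on $[r,s]$, and merges with $\pi_j$ at height $s$.

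Each labelled binary tree arises exactly once by attaching its last leaf. So $\Lambda_k$ is the sum, over shapes, of Lebesgue measure on the heights of the leaves and branch points. Given these heights, the increments along the edges are independent Brownian motions.

**Proposition 4.2.** *For each $k$, the rescaled $k$-tuple under $\mathbb Q_k$ converges weakly to $\Lambda_k$.*

**Proof.** The case $k=1$ is the invariance principle. Assume the result up to $k$, and call a set *negligible* if its $\mathbb L$-measure tends to $0$.

By Lemma 4.1 and Proposition 3.1(a), outside a negligible subset of $X_j$ we have $i(x)\ge3$ for path $j$, and all slabs of the $k$ paths and of the free path below $2n$, single or joint, have size at most $n^{1/4}$. By (4.1), when $\gamma^*$ joins, we may also assume that its steps in the window have length at most $n^{1/4}$.

*Step 1: the first encounter.* Let $W$ be the rescaled path from $(0,nr)$ in $\omega'$. It is independent of the $k$-tuple and converges to Brownian motion. Put $s=e_j(x)/n$.

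By Lemma 4.1, the limits in Proposition 3.1 hold in $L^1(\mathbb Q_k\otimes\mathbb P'\otimes dr)$. Hence, under $\mathbb L$ restricted to $X_j\cap\{R_j<\infty\}$, the distribution of the $k$-tuple together with $(r,W,s)$ converges to
$$\Lambda_k\otimes dr\otimes\text{Wiener}\otimes ds\quad\text{on }\{r\vee r_j<s<s_j\}.\tag{4.3}$$
On all of $X_j$, the limit is $\alpha'/\alpha$ times (4.3). Since $x\in K_{i(x)}$, the rescaled free path equals
$$W^*=W-W(s)+\pi_j(s)$$
up to a uniform error $o(1)$.

*Step 2: the free path avoids the other branches.* Under (4.3), fix $i\ne j$ and condition on the shape and all heights. Almost surely $s\ne s_{ij}$. For $a\in[r\vee r_i,s_{ij}]$,
$$\pi_i(a)-W^*(a)=\big[\pi_i(a)-\pi_i(s_{ij})-W(a)+W(s)\big]-\big[\pi_j(s)-\pi_j(s_{ij})\big].$$
As $a$ varies, the first bracket traces a translate of a Brownian range, which has zero volume because $D\ge2$. The second bracket is an independent non-degenerate Gaussian vector, since it uses a different part of the tree. So the graph of $W^*$ is disjoint from the graph of $\pi_i$ over $[r_i,s_{ij}]$.

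Fix $\varepsilon>0$. It follows that there is $\delta>0$ such that, for large $n$, the following hold on $X_j$ outside a set of measure $\varepsilon$:
$$s<1-2\delta,\qquad\text{the rescaled free path in the window is at distance }>2\delta\text{ from }\mathcal E\setminus\mathcal E_j.\tag{4.4}$$
We discard the exceptional sets. Step 2 also shows that the events $X_j$ overlap only on a negligible set. Indeed, on $X_i\cap X_j$ with $i>j$, the free path approaches branch $i$, which lies below $s_{ij}$.

*Step 3: comparison of the two splices.* Work on $X_j$. Both $\gamma^*$ and $\gamma^j$ follow the free path up to its first vertex $w$ above $\ell_{i(x)-1}$. This vertex is within rescaled distance $o(1)$ of path $j$. By (4.4), the two spliced configurations agree within rescaled distance $2\delta$ of $w$. So the two paths agree as long as the half-balls of either one stay in that neighbourhood.

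Suppose $R_j<\infty$. By Proposition 3.1(c), $R_j\le n^{1/4}$ outside a negligible set. Then $\gamma^*$ agrees with $\gamma^j$ and merges with path $j$ at rescaled height $s+o(1)$. In particular, it joins.

Conversely, suppose that $\gamma^*$ joins. If $k=1$, then $\gamma^*=\gamma^1$ and $R_1<\infty$. If $k\ge2$, we use the convergence of $\mathbb Q_2$, which is already established. Under $\Lambda_2$ the two paths are disjoint before they merge. So the $\mathbb Q_2$-measure of the pairs in which one path comes within $o(1)$ of the other, and then moves by more than $\delta$ before merging, tends to $0$. Lemma 4.1 and (4.1) transfer this to the pair formed by path $j$ and $\gamma^*$. Outside a negligible set, $\gamma^*$ therefore merges with path $j$ without moving more than $\delta$ from $w$. Then $\gamma^j$ does the same, and $R_j<\infty$.

*Conclusion.* Up to measure $C\varepsilon$, the event in (4.1) is the disjoint union of the events $X_j\cap\{R_j<\infty\}$. On the $j$th of these, $\gamma^*$ is close to $W^*$ until height $s$ and then merges with $\pi_j$. Summing (4.3) over $j$ gives $\Lambda_{k+1}$. Let $\varepsilon\to0$. ∎

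Since $a_{Tn}\sim Ta_n$, scaling gives the same result for any window $[0,Tn]$. The normalization of $\mathbb Q_k$ is then unchanged, and the heights in $\Lambda_k$ range over $[0,T]$.

## 5 Depth and volume of a basin

Moments alone do not exclude basins which are deep but carry little mass. We exclude them now. Note that $a_r\le r$ and that $a_r/r$ is non-increasing.

**Lemma 5.1.** *Let $N_r$ be the number of vertices of the DSF within graph distance $r$ of the origin. For all $q,r,\varepsilon>0$,*
$$\mathbb P(N_r\le\varepsilon ra_r)\le C_q\varepsilon^q.$$

**Proof.** Group the slabs of the path from the origin, after the initial one, into blocks of $2m$ slabs. Call a block *rich* if it contains at least $c_1ma_m$ vertices whose paths reach the path of the origin in at most $C_1m$ steps, using only half-balls inside the block. Richness is determined by the block, so these events are i.i.d. We claim that, for suitable constants, their probability is bounded below for all large $m$.

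Work under $\mathbb Q_1$ with $n=m$. Let $Y$ count the $v\in\mathcal C(u_1)$ with $t(v)\ge t(u_1)+m/4$ whose paths make at most $C_1m$ steps from the window, each of length at most $m$. Proposition 4.2 and Lemma 4.1 give
$$\mathbb Q_1[Y]\ge cma_m,\qquad\mathbb Q_1[Y^2]\le C(ma_m)^2.$$
By the Paley–Zygmund inequality, $Y\ge c_1ma_m$ with probability at least $c$. With probability tending to $1$, the first regeneration level of $u_1$ is below $t(u_1)+m/4$. When both events occur, the first block is rich. This proves the claim.

Since $N_r\ge r$, we may assume that $\varepsilon$ is small and $r\ge a_r\ge1/\varepsilon$. Take $m=\lceil M\sqrt\varepsilon\,r\rceil$, with $M$ a large constant. Then $m\ge M$, $C_1m\le r/2$ and $c_1ma_m>\varepsilon ra_r$. Except with probability $Ce^{-cr}$, the first $r/2$ steps cross the first $\lfloor c\varepsilon^{-1/2}\rfloor$ blocks. If one of these is rich, then $N_r>\varepsilon ra_r$. So the probability in question is at most $Ce^{-c/\sqrt\varepsilon}$. ∎

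**Proposition 5.2.** *For all $q>0$, $n\ge1$ and $\varepsilon\in(0,1]$,*
$$\mathbb P(H\ge n,\ V_{2n}\le\varepsilon na_n)\le C_q\varepsilon^q/a_n.$$
*Moreover, $\mathbb P(H\ge n)\le C/a_n$.*

**Proof.** Let $f_k$ count the vertices of $\mathcal T$ whose generation $g$ satisfies $|g-n|\le2^{-k}n$. On the event considered, $f_0\le\varepsilon na_n$, while $f_k\ge1$ for all $k$. So for some $k\ge0$,
$$f_k\le8^{-k}\varepsilon na_n,\qquad f_{k+1}>8^{-k-1}\varepsilon na_n.$$
Put $r=2^{-k-1}n$. The ball of radius $r$ about a vertex counted by $f_{k+1}$ consists of vertices counted by $f_k$. As $ra_r\ge4^{-k-1}na_n$, this ball has at most $2^{2-k}\varepsilon ra_r$ vertices.

By (F2) and Lemma 5.1, the expected number of vertices in generations at most $2n$ with so small a ball is at most $C_qn(2^{-k}\varepsilon)^{q+4}$. Markov's inequality therefore bounds the probability by
$$\sum_{k\ge0}\frac{C_qn(2^{-k}\varepsilon)^{q+4}}{8^{-k-1}\varepsilon na_n}\le\frac{C_q\varepsilon^q}{a_n}.$$
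For the second claim, take $\varepsilon=1$ and add $\mathbb P(V_{2n}>na_n)\le3/a_n$. ∎

In particular, $\mathcal T$ is almost surely finite. Call a vertex *$(r,A)$-wild* if its basin has depth at least $r$ and its path moves horizontally by more than $A\sqrt r$ during its first $3r$ steps.

**Lemma 5.3.** *For integers $r\ge1$ and for $A\ge1$, the origin is $(r,A)$-wild with probability at most $C_qA^{-q}/a_r$.*

**Proof.** By Proposition 5.2 we may assume $V_{2r}>ra_r/A$. If the origin is wild, the path of each of these $V_{2r}$ vertices moves by more than $A\sqrt r/2$ within $5r$ steps. By (F2) and (2.1), the expected number of vertices in generations at most $2r$ with such a path is at most $C_qrA^{-q-1}$. Apply Markov's inequality. ∎

## 6 Brownian tree

Set $\beta=\mu^2\alpha$. For $d=3$ this equals $4\pi\mu\sigma^2$.

Let $\Omega_n$ be the event that every $u\in\mathcal T$ of generation $g\le n^{1.1}$ satisfies
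$$|t(u)+\mu g|\le n^{2/3},\qquad|h(u)-u|\le n^{1/4}.$$
By (F2) and (2.1), $\mathbb P(\Omega_n^c)$ decays faster than any power of $n$. So we may work with
$$\mathbb M_n=b_n\,\mathbb P(\mathcal T^{(n)}\in\cdot\,,\ \Omega_n).$$

### 6.1 Moments

Let $F$ be a bounded Lipschitz function of the mutual distances and the $\varphi$-images of $o,u_1,\dots,u_k$. Suppose it vanishes whenever some $\mathsf d(o,u_i)$ exceeds a constant $T$. Then $\Phi_F=\int F\,d\nu^{\otimes k}$ is continuous on $\mathbb K$.

**Proposition 6.1.** *$\mathbb M_n[\Phi_F]\to\mathbb N[\Phi_F]$.*

**Proof.** Put $N=\mu n$. Define $\widetilde\Phi$ like $\Phi_F(\mathcal T^{(n)})$, but take the distance between $u$ and $u'$ to be $(2t(w)-t(u)-t(u'))/N$, where $w$ is the first common vertex of their paths.

By stationarity, $\mathbb E\widetilde\Phi$ is $1/N$ times the expected sum of the same functional over the basins of all vertices $v\in[0,1]^D\times[TN,(T+1)N]$. The contributing points $u_1,\dots,u_k$ belong to one class of the window $[0,(T+1)N]$. Transport mass horizontally from $v$ to $u_1$. With $\mathbb Q_k$ taken at scale $N$, this gives
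$$b_n\,\mathbb E\widetilde\Phi=\Big(\frac{\alpha Na_N}{nb_n}\Big)^{k-1}\mathbb Q_k\Big[\frac1n\sum_vF\Big].$$
Here $v$ runs over the vertices common to all $k$ paths with heights in $[TN,(T+1)N]$.

The prefactor tends to $1$. By (2.1) and Lemma 4.1, $1/n$ times the counting measure on the rescaled heights of the vertices of path $1$ converges to Lebesgue measure, with uniformly integrable mass. So Proposition 4.2 shows that the right side converges to the integral of $F$ under $\Lambda_k$, with the root placed on the common trunk at a height in $[T,T+1]$ chosen by Lebesgue measure.

For each height of the root, the shapes and edge lengths are distributed as in (N2), with independent Brownian increments along the edges. Hence $b_n\mathbb E\widetilde\Phi\to\mathbb N[\Phi_F]$.

In particular, $b_n$ times any moment of the rescaled mass of $\mathcal T$ above height $-(T+1)N$ is bounded. On $\Omega_n$, the two distances differ by $O(n^{-1/3})$ on all contributing vertices. Off $\Omega_n$, the contribution of $\widetilde\Phi$ tends to $0$ by the Cauchy–Schwarz inequality. The result follows. ∎

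### 6.2 Tightness

**Proposition 6.2.** *For each $\delta>0$, the restrictions of $\mathbb M_n$ to $\{H\ge\delta\}$ have bounded mass and are tight. Under any limit, $\nu$ has full support almost everywhere.*

**Proof.** The masses are bounded by Proposition 5.2. By the compactness criterion of [ADH] and the Arzelà–Ascoli argument, it suffices to verify three statements. Each must hold, for large $n$, outside a set of arbitrarily small $\mathbb M_n$-measure.

*(i) $H$ and $V$ are bounded.* Proposition 5.2 gives $\limsup\mathbb M_n(H>T)\le C/T$. Also $\mathbb M_n(H\le T,\ V>M)\le(T+1)/M$, since $\mathbb EV_g=g+1$. Below we assume $H\le T$.

*(ii) Balls of a given radius have mass bounded below.* Let $r=\lceil\rho n\rceil$ with $0<\rho<\delta$. Call a vertex *thin* if its basin has depth at least $r$, but at most $\varepsilon ra_r$ vertices in its generations up to $2r$. By (F2) and Proposition 5.2, the $\mathbb M_n$-measure of the event that some vertex in a generation $0,r,2r,\ldots\le Tn$ is thin is at most $C(\rho,T)\varepsilon$.

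For $u$ in generation $g$, let $w_r(u)$ be the vertex of its path in generation $r(\lfloor g/r\rfloor-1)^+$. It is within distance $2r$ of $u$, and its basin has depth at least $r$. If it is not thin, the ball of radius $4r$ about $u$ contains more than $\varepsilon ra_r$ vertices of $\mathcal T$. This proves (ii). Together with (i) it bounds covering numbers, and it gives full support in the limit.

*(iii) The maps $\varphi$ are asymptotically equicontinuous.* The vertical co-ordinate is controlled by $\Omega_n$. For the horizontal one, take a small $\rho>0$ and a power of two $J\in[\rho n,2\rho n)$. For $r=1,2,4,\dots,J$, put $A_r=(n/r)^{1/4}$. By (F2) and Lemma 5.3 with $q=12$, the measure of the event that, for some such $r$, a vertex in a generation $0,r,2r,\ldots\le Tn$ is $(r,A_r)$-wild is at most
$$C_T\sum_r\frac nr\cdot\frac{a_n}{a_r}\Big(\frac rn\Big)^3\le C_T\sum_r\frac rn\le C_T\rho.$$
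Suppose there is no such vertex. The vertex $w_{2r}(u)$ is at most $3r$ steps downstream of $w_r(u)$. If $u'\in\mathcal T$ is at most $J$ steps downstream of $u$, then $w_J(u')$ is at most $J$ steps downstream of $w_J(u)$. Chaining along these vertices gives
$$|\bar u-\bar u'|\le2n^{1/4}+3\sum_rA_r\sqrt r\le2n^{1/4}+C\rho^{1/4}\sqrt n.$$
Any two vertices within distance $J$ have a common downstream vertex within $J$ steps. This proves (iii). ∎

### 6.3 Proofs of the theorems

**Proof of Theorem 1.1.** By Proposition 6.2 and a diagonal argument, every subsequence has a further subsequence along which $\mathbb M_n$ converges to a measure $\mathbb M$ on $\{H>0\}$. Convergence here is against bounded continuous functions which vanish when $H$ is small.

Proposition 6.1 bounds $\mathbb M_n[\Phi_F^2]$. It also gives
$$\limsup_n\mathbb M_n\big[|\Phi_F|;\ H\le\delta\big]=O(\delta^{2k-1}).$$
Hence $\mathbb M[\Phi_F]=\mathbb N[\Phi_F]$ for all $k$ and $F$. So the distances and positions of $k$ points sampled from $\nu$ have the same distribution under $\mathbb M$ and $\mathbb N$.

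Put $\nu^*=e^{-\mathsf d(o,\cdot)}\nu$ and $m=\nu^*(X)$. By (N2), $\mathbb N[m^k]\le(2k-3)!!\le2^kk!$. For bounded $F\ge0$, the finite measure
$$\mathbb N\Big[\int F\,d(\nu^*)^{\otimes k};\ m\in\cdot\Big]$$
therefore has an exponential moment. It has the same moments as its counterpart under $\mathbb M$, so the two are equal.

Consequently $m$, together with the distances and positions of an i.i.d. sequence sampled from $\nu^*/m$, has the same distribution under $\mathbb M$ and $\mathbb N$. By full support this sequence is dense, so it determines the rooted space and $\varphi$. By the law of large numbers, together with $m$, it determines $\nu$. Thus $\mathbb M=\mathbb N$. Since $\mathbb N(H=\delta)=0$, the theorem follows. ∎

**Proof of Theorem 1.2.** The tail of $H$ follows from Theorem 1.1 and (N1). Given $m$, choose $n$ with $nb_n\sim m$. Then
$$b_n\,\mathbb P(V\ge m,\ H<\delta n)\le b_n(\delta n+1)/m\to\delta.$$
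Letting $\delta\to0$, we see that $b_n\mathbb P(\mathcal T^{(n)}\in\cdot\,,V\ge m)$ converges to $\mathbb N(\,\cdot\,,V\ge1)$. By (N1), $\mathbb P(V\ge m)\sim\sqrt{2/\pi}\,/b_n$, and conditionally on this event, $\sqrt{b_n/n}\,H/\sqrt V$ converges in law to $2\max\mathbf e$.

For $d\ge4$ we have $b_n\sim\sqrt{\beta m}$. For $d=3$ we have $b_n\sim\sqrt{2\beta m/\log m}$, and $\log V\sim2\log n$ in conditional probability. Substitution gives the stated formulas. ∎

**Proof of Theorem 1.3.** Let $G:\mathbb K\to[0,1]$ be continuous. Write $G(u)$ for its value on the rescaled ball of radius $r$ about $u$, rooted at $u$ and translated so that $\varphi(u)=0$. If $u\in\mathcal T$ has generation greater than $rn$, its ball in the DSF lies in $\mathcal T$. Averaging (F2) over the generations between $rn$ and $(r+1)n$ gives
$$\mathbb E[G(0)]=(1+o(1))\,b_n\mathbb E\big[\Psi(\mathcal T^{(n)})\big],\qquad\Psi=\int\mathbf 1(r<\mathsf d(o,u)<r+1)\,G(u)\,\nu(du).$$
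The limit tree is geodesic, and by (N2) the relevant spheres have zero mass. So $\Psi$ is continuous $\mathbb N$-almost everywhere, and it vanishes when $H\le r$. Theorem 1.1 gives $\liminf\mathbb E[G(0)]\ge\mathbb N[\Psi]$. By (N2) and (N3), $\mathbb N[\Psi]$ is the expectation of $G$ on the ball of $\mathcal T^\infty$. The same inequality for $1-G$ completes the proof. ∎

## 7 The discrete DSF

Give the sites of $\mathbb Z^d$ i.i.d. uniform labels, and call a site open if its label is less than $p$. In the discrete DSF, $h(z)$ is the $\ell^1$-nearest open site of greater height, with ties decided by the labels. In Howard's model it is the nearest open site of height $t(z)+1$, with ties broken uniformly. We store the independent tie-breaking variable of $z$ at the site just above $z$.

In both models, let $B(z)$ be the set of sites of allowed height within $\ell^1$-distance $\|h(z)-z\|_1$ of $z$. Facts (F1) and (F2) hold, except that the explored region may contain open sites which lost a tie.

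**Proof of Theorem 1.4.** Call $\ell$ a regeneration level if the path has a vertex at height $\ell$ and no earlier set $B(z_i)$ reaches above $\ell$. That vertex is the base. The configuration above it is unconditioned, so the slabs are i.i.d., and their thickness is $1$ with probability at least $p$. Their sizes have exponential tails. For the discrete DSF this is proved in Section 2 of [RSS]. In Howard's model every slab is a single step.

This replaces Section 2. Both models are connected for $d=3$ ([RSS], Theorem 1.1, and [GRS]), which replaces Theorem A. Sections 3–6 then apply with the following changes.

1. The splice takes its labels from $\omega$ on $\mathcal E$ and from $\omega'+x$ elsewhere. Starting heights are integers, and $dx$ is $p$ times counting measure on $\mathbb Z^D$. The definition of $\mathbb Q_k$ has an extra factor $1/p$. Formula (4.1) then follows by conditioning on the label of the new site.

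2. In Lemma 4.1, count all sites of $\mathcal E_j$ in the window in place of the vertices of path $j$. This number is still $O(n)$ in every $L^q$.

3. To show $\theta_\infty>0$, require the site just above $y_0$ to be open in $\omega$. Require all other sites of positive height within distance $3\|x\|_1$, in both configurations, to be closed. The spliced path then steps to that open site.

4. The steps of $S$ take the value $0$ and each unit vector with positive probability. So Lemma 8.1 holds for counting measure, by the same proof with $f=\mathbf 1_{\{0\}}$ and Fourier integrals over the torus.

For $d=3$, the factor $p$ in $dx$ gives $\alpha=4\pi p\sigma^2/\mu$, and hence $\beta=4\pi p\mu\sigma^2$. ∎

## 8 Appendix

**Lemma 8.1.** *Let $(S_{i+1}-S_i,\rho_i)$, $i\in\mathbb Z$, be i.i.d., with $S_0=0$. Suppose the steps are symmetric in $\mathbb R^2$, with a density and covariance $\varsigma^2I$. Suppose $\rho_i\ge1\vee|S_{i+1}-S_i|$ has exponential tails. Let $K_i$ be the disc with centre $S_i$ and radius $\rho_i$, and let $U_N$ be the area of $K_1\cup\dots\cup K_N$. Then*

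*(i) $U_N\log N/N\to2\pi\varsigma^2$ in every $L^q$;*

*(ii) $\mathbb P(x\notin K_{-1}\cup\dots\cup K_{-m})\le C\log(2+|x|)/\log m$ for $m\ge2$.*

**Proof.** Let $f\ge0$ be smooth and radial, supported in the unit disc, with integral $1$. Put $G_N(x)=\sum_{j=0}^N\mathbb Ef(x+S_j)$.

The characteristic function $\phi$ of a step is real. It satisfies $\phi(\theta)=1-\varsigma^2|\theta|^2/2+O(|\theta|^4)$ and $1-|\phi(\theta)|\ge c(|\theta|^2\wedge1)$. Fourier inversion gives $G_N(0)=(2\pi\varsigma^2)^{-1}\log N+O(1)$, and
$$|G_N(0)-G_N(x)|\le C\int|\hat f(\theta)|\,\frac{1-\cos\langle\theta,x\rangle}{1-|\phi(\theta)|}\,d\theta\le C\log(2+|x|).$$
Thus, uniformly in $N\ge2$ and $x$,
$$G_N(x)=\frac{\log N}{2\pi\varsigma^2}+O(\log(2+|x|)).\tag{8.1}$$

Stopping at the first visit to the unit disc about $x$, we obtain
$$\sum_{j=1}^N\mathbb Ef(S_j-x)\le\mathbb P\big(|S_j-x|\le1\text{ for some }1\le j\le N\big)\sup_{|v|\le1}G_N(v).\tag{8.2}$$
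Applied to the reversed walk, (8.1) and (8.2) prove (ii). Integrating (8.2) over $x$ gives $\mathbb EU_N\ge(2\pi\varsigma^2-o(1))N/\log N$.

For the upper bound, put $m=\lfloor N/\log N\rfloor$. The discs of radius greater than $\log^2N$ have total expected area $o(1)$. Suppose $i\le N$ is the first positive index with $x\in K_i$, and $\rho_i\le\log^2N$. Then $|S_{i+1}-x|\le2\log^2N$. By (8.1), the conditional expectation of $\sum_{j=i+1}^{i+1+m}f(S_j-x)$ is at least $(1-o(1))(2\pi\varsigma^2)^{-1}\log N$. The integral over $x$ of $\sum_{j=1}^{N+m+1}f(S_j-x)$ is $N+m+1$. Hence
$$\mathbb EU_N\sim2\pi\varsigma^2N/\log N.$$

Finally, split the indices into blocks of length $m'=\lceil N/\log^3N\rceil$. Then $U_N\le U'$, where $U'$ is a sum of $\lceil N/m'\rceil$ independent copies of $U_{m'}$. We have $\mathbb EU'\sim\mathbb EU_N$, and
$$\|U'-\mathbb EU'\|_q\le C_q\sqrt{Nm'}=o(N/\log N).$$
The non-negative variable $(U'-U_N)\log N/N$ has mean tending to $0$ and is bounded in every $L^q$. So it tends to $0$ in every $L^q$, which proves (i). ∎

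## References

[ADH] R. Abraham, J.-F. Delmas and P. Hoscheit. A note on the Gromov–Hausdorff–Prokhorov distance between (locally) compact metric measure spaces. *Electron. J. Probab.* 18 (2013).

[Al] D. Aldous. The continuum random tree I, III. *Ann. Probab.* 19 (1991), 21 (1993).

[ALW] S. Athreya, W. Löhr and A. Winter. The gap between Gromov-vague and Gromov–Hausdorff-vague topology. *Stochastic Process. Appl.* 126 (2016).

[ANS] E. Archer, A. Nachmias and M. Shalev. The GHP scaling limit of uniform spanning trees in high dimensions. *Comm. Math. Phys.* 405 (2024).

[BB] F. Baccelli and C. Bordenave. The radial spanning tree of a Poisson point process. *Ann. Appl. Probab.* 17 (2007).

[BCK] M. Barlow, D. Croydon and T. Kumagai. Subsequential scaling limits of simple random walk on the two-dimensional uniform spanning tree. *Ann. Probab.* 45 (2017).

[BCL] M. Bramson, J. T. Cox and J.-F. Le Gall. Super-Brownian limits of voter model clusters. *Ann. Probab.* 29 (2001).

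[BG] M. Bramson and D. Griffeath. Asymptotics for interacting particle systems on $\mathbb Z^d$. *Z. Wahrsch. Verw. Gebiete* 53 (1980).

[BH] A. Blanc-Renaudie and T. Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

[CSST] D. Coupier, K. Saha, A. Sarkar and V. C. Tran. The 2d-directed spanning forest converges to the Brownian web. *Ann. Probab.* 49 (2021).

[CT] D. Coupier and V. C. Tran. The 2D-directed spanning forest is almost surely a tree. *Random Structures Algorithms* 42 (2013).

[DE] A. Dvoretzky and P. Erdős. Some problems on random walk in space. *Proc. Second Berkeley Symposium* (1951).

[GRS] S. Gangopadhyay, R. Roy and A. Sarkar. Random oriented trees: a model of drainage networks. *Ann. Appl. Probab.* 14 (2004).

[GS] T. Garcia-Sanchez. The directed spanning forest: coalescence versus dimension. arXiv:2507.13289.

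[LG1] J.-F. Le Gall. The uniform random tree in a Brownian excursion. *Probab. Theory Related Fields* 96 (1993).

[LG2] J.-F. Le Gall. *Spatial Branching Processes, Random Snakes and Partial Differential Equations*. Birkhäuser, 1999.

[Li] T. Lindvall. *Lectures on the Coupling Method*. Wiley, 1992.

[LP] G. Last and M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.

[PR] Y. Peres and D. Revelle. Scaling limits of the uniform spanning tree and loop-erased random walk on finite graphs. arXiv:math/0410430.

[RSS] R. Roy, K. Saha and A. Sarkar. Random directed forest and the Brownian web. *Ann. Inst. H. Poincaré Probab. Statist.* 52 (2016); arXiv:1301.3766.

[RSS2] R. Roy, K. Saha and A. Sarkar. Hack's law in a drainage network model: a Brownian web approach. *Ann. Appl. Probab.* 26 (2016).

[Sa] K. Saha. Continuum random tree as the scaling limit for a drainage network model: a Brownian web approach. arXiv:1704.00429.

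[Saw] S. Sawyer. A limit theorem for patch sizes in a selectively-neutral migration model. *J. Appl. Probab.* 16 (1979).

[Sp] F. Spitzer. *Principles of Random Walk*, 2nd ed. Springer, 1976.
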